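# Integral cleanness of cuspidal character sheaves, and Mautner's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig proved that cuspidal character sheaves are clean with coefficients in $\bar{\mathbb Q}_\ell$. We prove that they are clean with integral and mod $\ell$ coefficients for every very good prime $\ell$, over a ground field of any characteristic $p\ne\ell$. This proves Mautner's cleanness conjecture. When $p$ is zero or good, we determine exactly the primes at which a given cuspidal character sheaf is integrally clean. The method also gives a case-free, computer-free proof of Lusztig's theorem.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p\ge0$, and let $\ell\neq p$ be a prime. Let $\mathbb K$ be a sufficiently large finite extension of $\mathbb Q_\ell$, with ring of integers $\mathbb O$ and residue field $\mathbb F$. All sheaf functors are derived.

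A local system $\mathcal E$ on a locally closed subvariety $j:\Sigma\hookrightarrow G$ is *clean* if $j_!\mathcal E\to j_*\mathcal E$ is an isomorphism. Its IC extension is then its extension by zero. By Nakayama's lemma, a free $\mathbb O$-local system $\mathcal E_{\mathbb O}$ is clean if and only if its reduction $\mathcal E_{\mathbb F}$ is clean. In that case $\mathcal E_{\mathbb K}$ is clean too.

### Previous results

Cuspidal character sheaves are clean over $\bar{\mathbb Q}_\ell$. Lusztig [L3] proved this under restrictions on $p$, Ostrik [Os] treated all but two of the remaining sheaves, and Lusztig [L4] finished the proof. That proof is case by case and relies in part on computer calculations. The shorter proof of Rider and Russell [RR], for the nilpotent cone in good characteristic, also uses the classification of cuspidal pairs.

These results do not control torsion in the stalks of $j_*\mathcal E_{\mathbb O}$. For $k=\mathbb C$, Mautner conjectured that cuspidal local systems on nilpotent orbits stay clean modulo every *rather good* prime, meaning a good prime not dividing $|Z(G)/Z(G)^\circ|$; see [AHJR2, Conjecture 1.2]. Achar, Henderson, Juteau and Riche [AHJR2, Theorem 1.3] proved this in two situations:

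- $\ell$ does not divide the order of the Weyl group;
- every simple factor is of type $A$, $B_4$, $C_3$, $D_5$, or exceptional.

Achar and Chatterjee [AC] developed tools aimed at the remaining classical groups. To our knowledge, the conjecture has remained open for these groups.

### New results

A prime is *very good* for a reductive group if it is good and does not divide $m$ for any simple factor of type $A_{m-1}$.

**Theorem A.** Let $IC(\bar\Sigma,\mathcal E_{\mathbb K})[\dim\Sigma]$ be a cuspidal character sheaf on $G$, and let $\mathcal E_{\mathbb O}$ be any lattice in $\mathcal E_{\mathbb K}$. Let $s$ be the semisimple part of an element of $\Sigma$, and put $H=Z_G(s)^\circ$.

1. $\mathcal E_{\mathbb K}$ is clean.
2. If $\ell$ is very good for $H$, then $\mathcal E_{\mathbb O}$ and $\mathcal E_{\mathbb F}$ are clean.
3. Suppose that $\ell$ is not very good for some simple factor $H_1$ of $H$. If $H_1$ is exceptional, suppose also that $p$ is zero or good for $H_1$. Then $\mathcal E_{\mathbb O}$ and $\mathcal E_{\mathbb F}$ are not clean.

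Part (1) is the theorem of [L4], with a new proof. Parts (2) and (3) are new statements. The element $s$ is isolated, so by the Borel–de Siebenthal list (2) applies whenever $\ell$ is very good for $G$.

For $p$ zero or good, (2) and (3) together give a necessary and sufficient condition. The only cases left undecided have both $p$ and $\ell$ bad for an exceptional factor of $H$. The classification of cuspidal pairs is not used for (1) or (2).

**Corollary B.** Mautner's cleanness conjecture holds for every complex connected reductive group.

Consequently [AHJR2, Theorem 1.6] becomes unconditional. In rather good characteristic, the supercuspidal pairs are exactly the reductions of the characteristic-zero cuspidal pairs, and the equivariant derived category of the nilpotent cone decomposes orthogonally according to supercuspidal data.

Let $\Lambda$ be $\mathbb K$ or $\mathbb F$. Call a conjugation-equivariant complex $A$ on $G$ *cuspidal* if
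$$R\Gamma_c(xU_P,A)=0\quad\text{for every proper parabolic }P\text{ and every }x\in P,$$
where $U_P$ is the unipotent radical. For $G$ semisimple, let $Y\subset G$ be the set of $g$ such that $Z_G(g_s)^\circ$ lies in no proper Levi subgroup. The main step towards Theorem A is the following.

**Theorem C.** Let $G$ be semisimple and simply connected. If $\Lambda=\mathbb F$, assume that $\ell$ is very good. Let $A,B$ be equivariant perverse $\Lambda$-sheaves on $G$, with $A$ cuspidal and $B$ supported on $Y$. Then
$$\operatorname{Ext}^i_G(A,B)=\operatorname{Ext}^i_G(B,A)=0\qquad(i\ne0).$$
If $A$ is simple, it is a shift of the extension by zero of a clean local system on a conjugacy class.

### Method and credits

In §3 we prove a duality, valid for all $\ell$, that bounds the non-equivariant Ext groups. In §4 we show that the equivariant Ext groups vanish in large degrees. Comparing top degrees gives Theorem C.

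The duality is inspired by the relation between Serre functors, Deligne–Lusztig duality and the wonderful compactification in [BBK, GY, YD]. We prove the version we need directly. Sections 4 and 6 use equivariant localization and Smith theory, in the spirit of Quillen [Q] and Treumann [Tr]. The passage to modular reductions follows [AHJR1, Proposition 2.22], and the reduction to unipotent support follows [L3, 7.11].

## 2. Preliminaries

We write $D(X)$ for the bounded constructible étale derived category with coefficients in $\Lambda$, and $D_G(X)$ for its equivariant version. Ext and $R\mathrm{Hom}$ without a subscript are non-equivariant. We write $\mathbb D$ for Verdier duality and $\omega$ for dualizing complexes, and we omit Tate twists. Finite extensions of the coefficient field are harmless and are made freely. In §§2–4, $G$ is semisimple.

The set $Y$ is a finite union of fibres of the Steinberg map, so it is closed. It contains finitely many conjugacy classes, because reductive groups have finitely many unipotent classes [L1]. Put $V=G\smallsetminus Y$.

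For a parabolic $P=LU_P$, let
$$L'=\{l\in L: Z_G(l_s)^\circ\subset L\}.$$
This is the open subset of $L$ on which $\operatorname{Ad}(l)-1$ is invertible on $\mathfrak g/\mathfrak l$. We have the standard isomorphism
$$U_P\times L'\xrightarrow{\ \sim\ }L'U_P,\qquad (u,l)\mapsto ulu^{-1}.\tag{2.1}$$
The set $V$ is the union of the conjugates of the sets $L'$, for $L$ a proper standard Levi subgroup.

If $A$ is equivariant and $l\in L'$, then (2.1) gives $R\Gamma_c(lU_P,A)=A_l[-2\dim U_P]$. Hence **every cuspidal complex is supported on $Y$**.

Let $\pi:P\to L$ be the projection and put $\operatorname{Res}_PA=\pi_!(A|_P)$. Thus $A$ is cuspidal if and only if $\operatorname{Res}_PA=0$ for all proper $P$.

**Lemma 2.1.** The functor $\operatorname{Res}_P$ takes equivariant perverse sheaves with unipotent support to perverse sheaves. It is therefore exact on that category.

*Proof.* This is the usual argument. Let $C$ be a unipotent class of $G$, and let $l$ lie in a unipotent class $c$ of $L$. By [L2, Proposition 1.2],
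$$\dim(C\cap lU_P)\le\tfrac12(\dim C-\dim c).$$
For $A$ perverse, $A|_C$ lies in degrees $\le-\dim C$. So $(\operatorname{Res}_PA)_l$ lies in degrees $\le-\dim c$, and $\operatorname{Res}_PA\in{}^pD^{\le0}$.

Braden's theorem [Br, Ri], applied to a cocharacter defining $P$, gives $\mathbb D\operatorname{Res}_PA\cong\operatorname{Res}_{P^-}\mathbb DA$, where $P^-$ is the opposite parabolic. Hence also $\operatorname{Res}_PA\in{}^pD^{\ge0}$. ∎

## 3. A duality theorem

In this section $\ell\ne p$ is arbitrary. Write $R\Gamma(G)=R\Gamma(G,\Lambda)$, and let $^\vee$ denote the linear dual.

**Theorem 3.1.** Let $A,B\in D_G(G)$, with $A$ cuspidal and $B$ supported on $Y$. Then
$$R\mathrm{Hom}(A,B)^\vee\otimes R\Gamma(G)\;\cong\;R\mathrm{Hom}(B,A)\otimes R\Gamma(G)^\vee .$$

Let $p_1,p_2:G\times G\to G$ be the projections, and define $a:G\times G\to G\times G$ by $a(g,y)=(gyg^{-1},y)$. For $\mathcal K\in D(G\times G)$ and $F\in D(G)$ put
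$$\Phi(\mathcal K)=p_{2!}(p_1^*A\otimes\mathcal K),\qquad \Theta(F)=\Phi\big(a_*(\Lambda\boxtimes F)\big).$$
The map $a$ is $G\times G$-equivariant. Here $G\times G$ acts on the target by conjugation, and on the source by $(h_1,h_2)(g,y)=(h_1gh_2^{-1},h_2yh_2^{-1})$.

**Lemma 3.2.** $\Theta(\omega_G)\cong A\otimes R\Gamma(G)^\vee$.

*Proof.* The projection formula and the equivariance of $A$ give $\Phi(a_!\Lambda)\cong A\otimes R\Gamma_c(G)$. By Poincaré duality, it is enough to show that $\Phi$ kills the cone of $a_!\Lambda\to a_*\Lambda$.

Let $\mathbf X$ be the wonderful compactification of $G_{ad}$. Fix a maximal torus $T$, simple roots $\alpha_1,\dots,\alpha_r$, and the corresponding maximal unipotent subgroups $U^\pm$. We use the following facts, which hold in every characteristic [BK, §6.1].

- $\mathbf X$ has an open chart $\mathbf X_0\cong U^-\times\mathbb A^r\times U^+$, with points $z=u^-tu$. The torus $T_{ad}$ is embedded in $\mathbb A^r$ by the coordinates $\alpha_i(t)^{-1}$.
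- Every $G\times G$-orbit in $\partial\mathbf X=\mathbf X\smallsetminus G_{ad}$ contains a point $z_I\in\mathbb A^r$, where $I\subsetneq\{1,\dots,r\}$. Its coordinates are $1$ for $i\in I$ and $0$ otherwise.
- The stabilizer of $z_I$ lies in $P_I\times P_I^-$, where $P_I$ is the standard parabolic of type $I$.

Define
$$b:G\times G\to G\times G\times\mathbf X,\qquad b(g,y)=(gyg^{-1},y,\bar g),$$
where $\bar g$ is the image of $g$ in $G_{ad}$. Put $M=b_*\Lambda$. The map $b$ is finite over $G\times G\times G_{ad}$, and $\mathbf X$ is proper. So the cone of $a_!\Lambda\to a_*\Lambda$ is the direct image of $M|_{G\times G\times\partial\mathbf X}$.

By proper base change and equivariance, it suffices to prove that, for all $y\in G$ and all $I$,
$$R\Gamma_c(G,A\otimes M_{y,I})=0,\qquad\text{where } M_{y,I}=M|_{G\times\{y\}\times\{z_I\}}.\tag{3.1}$$

The image of $b$ lies in the closed set $\{(x,y,z):xz=zy\}$. Hence $M_{y,I}$ is supported on $P_I$.

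The map $(t,v)\mapsto t^{-1}vt$ extends to a morphism $\mathbb A^r\times U^+\to U^+$, written $(t,v)\mapsto c_t(v)$. Each $c_t$ is a homomorphism, and $c_{z_I}$ is trivial on $U_{P_I}$. Let $U^+$ act on $G\times G\times\mathbf X_0$ by
$$v\cdot(x,y,z)=\big(u^-v(u^-)^{-1}x,\ \ u^{-1}c_t(v)u\,y,\ \ z\big),\qquad z=u^-tu .$$
Over $\mathbf X_0$ this action lifts through $b$, by $v\cdot(g,y)=(g,u^{-1}c_t(v)u\,y)$ for $\bar g=u^-tu$. So $M$ is $U^+$-equivariant over $\mathbf X_0$.

Over $z_I$, the subgroup $U_{P_I}$ acts by $(x,y)\mapsto(vx,y)$. Therefore $M_{y,I}$ is a constant complex on each coset $U_{P_I}x$. For $x\in P_I$ we get
$$R\Gamma_c(U_{P_I}x,A\otimes M_{y,I})\cong R\Gamma_c(U_{P_I}x,A)\otimes(M_{y,I})_x=0 .$$
Pushing forward along $P_I\to P_I/U_{P_I}$ proves (3.1). ∎

**Lemma 3.3.** Let $\jmath:V\hookrightarrow G$ be the inclusion. Then $\Theta(\jmath_*F)=0$ for all $F\in D(V)$.

*Proof.* Fix a proper parabolic $P=LU$, and define $\varphi_L:G\times L'\to G$ by $\varphi_L(h,l)=hlh^{-1}$. We first show that
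$$\Theta(\varphi_{L*}E)=0\qquad\text{for all }E\in D(G\times L').\tag{3.2}$$
Smooth base change and the substitution $g\mapsto gh^{-1}$ give
$$a_*(\Lambda\boxtimes\varphi_{L*}E)=e_*(\Lambda\boxtimes E),\qquad e(g,h,l)=(glg^{-1},hlh^{-1}).$$
Let $P$ act on itself and on $L=P/U$ by conjugation. Consider the square
$$\begin{array}{ccc}
G\times G\times L'&\xrightarrow{\ e'\ }&(G\times^PP)\times G\\
\downarrow&&\downarrow{\scriptstyle q}\\
G/U\times G\times L'&\longrightarrow&(G\times^PL)\times G,
\end{array}$$
whose horizontal maps are both given by $(g,h,l)\mapsto([g,l],hlh^{-1})$. It is cartesian by (2.1), and $q$ is smooth. The complex $\Lambda\boxtimes E$ is pulled back from the lower left corner. So $e'_*(\Lambda\boxtimes E)=q^*N$ for some complex $N$.

We have $e=(\mu\times\mathrm{id})\circ e'$, where $\mu[g,x]=gxg^{-1}$ is proper. By the projection formula, $\Theta(\varphi_{L*}E)$ is the $!$-direct image, to the last factor $G$, of
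$$q_!(\mu^*A\boxtimes\Lambda)\otimes N.$$
The stalks of $q_!(\mu^*A\boxtimes\Lambda)$ are the complexes $R\Gamma_c(glUg^{-1},A)$, which vanish. This proves (3.2).

The maps $\varphi_L$, for the proper standard Levi subgroups, combine to a surjection $\varphi:\bigsqcup_L G\times L'\to V$. We now use the ordinary t-structure. Let $F\in D^{\ge0}(V)$, and let $F'$ be the cone of $F\to\varphi_*\varphi^*F$. This map is injective on $\mathcal H^0$ because $\varphi$ is surjective, so $F'\in D^{\ge0}(V)$. By (3.2),
$$\Theta(\jmath_*F)\cong\Theta(\jmath_*F')[-1].$$
Choose $c$ with $A\in D^{\ge c}$. Then $\Theta\jmath_*$ sends $D^{\ge0}$ into $D^{\ge c}$. Iterating, we find $\Theta(\jmath_*F)\in D^{\ge c+m}$ for every $m$. Hence it is zero. ∎

*Proof of Theorem 3.1.* Let $i:Y\hookrightarrow G$ be the inclusion and put $\mathcal K_0=a_*(\Lambda\boxtimes i_*\omega_Y)$. Apply $\Theta$ to the triangle $i_*\omega_Y\to\omega_G\to\jmath_*\omega_V$. The two lemmas give
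$$\Phi(\mathcal K_0)\cong A\otimes R\Gamma(G)^\vee.\tag{3.3}$$

For $\mathcal K\in D(G\times G)$ put $\Psi(\mathcal K)=p_{1*}R\mathcal Hom(p_2^*B,\mathcal K)$. There is an evaluation map $\Psi(\mathcal K)\boxtimes B\to\mathcal K$. Applying $\Phi$ and then adjunction gives a morphism of triangulated functors of $\mathcal K$:
$$\beta_{\mathcal K}:R\Gamma_c\big(G,A\otimes\Psi(\mathcal K)\big)\longrightarrow R\mathrm{Hom}\big(B,\Phi(\mathcal K)\big).$$
Suppose $\mathcal K=K_1\boxtimes K_2$. The Künneth formulas give $\Psi(\mathcal K)=K_1\otimes R\mathrm{Hom}(B,K_2)$ and $\Phi(\mathcal K)=R\Gamma_c(G,A\otimes K_1)\otimes K_2$. They identify $\beta_{\mathcal K}$ with the identity of
$$R\Gamma_c(G,A\otimes K_1)\otimes R\mathrm{Hom}(B,K_2).$$
So $\beta$ is an isomorphism on the triangulated subcategory generated by external products.

The complex $\mathcal K_0$ belongs to this subcategory. Indeed, it is $G\times G$-equivariant and supported on $Y\times Y$, which has finitely many orbits. So it is a finite iterated extension of shifts of irreducible equivariant local systems on orbits $C_1\times C_2$, extended by zero. These correspond to irreducible representations of a product of two finite groups. For $\Lambda$ large enough, they are external products.

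It remains to compute $\Psi(\mathcal K_0)$. Since $B$ is supported on $Y$, we have $R\mathcal Hom(B,i_*\omega_Y)=\mathbb DB$. Let $\mathrm{act}=p_1\circ a$ be the conjugation map, which is isomorphic to a projection with fibre $G$. Then
$$\Psi(\mathcal K_0)=\mathrm{act}_*(\Lambda\boxtimes\mathbb DB)\cong\mathrm{act}_*\mathrm{act}^*\mathbb DB\cong\mathbb DB\otimes R\Gamma(G).$$
Finally, $R\Gamma_c(G,A\otimes\mathbb DB)=R\mathrm{Hom}(A,B)^\vee$. So by (3.3), $\beta_{\mathcal K_0}$ is the required isomorphism. ∎

Let $h$ be the largest integer with $H^h(G,\Lambda)\ne0$.

**Corollary 3.4.** If moreover $A$ and $B$ are perverse, then $\operatorname{Ext}^i(A,B)=\operatorname{Ext}^i(B,A)=0$ for $i>h$.

*Proof.* Negative Ext groups between perverse sheaves vanish. So the left side in Theorem 3.1 lies in degrees $\le h$, and the right side lies in degrees $\ge-h$. The right side has $R\mathrm{Hom}(B,A)$ as a direct summand, and the left side has $R\mathrm{Hom}(A,B)^\vee$ as a direct summand. ∎

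## 4. Proof of Theorem C

### Localization

Let $S\subset S'$ be smooth closed subgroups of a maximal torus $T$, acting on $G$ by conjugation. Each character $\chi$ of $S'$ has a Chern class $c_1(\chi)\in H^2(BS',\Lambda)$. Call an $S'$-equivariant complex *$S$-torsion* if its identity morphism is killed by a product of classes $c_1(\chi)$ with $\chi|_S\ne1$.

Pullback and both direct images along equivariant maps are $H^*(BS')$-linear, so they preserve $S$-torsion objects. If two terms of a distinguished triangle are $S$-torsion, so is the third: it is killed by the product of the two annihilating classes.

**Lemma 4.1.** Let $X\subset G$ be locally closed and $S'$-stable, with $X^S=\emptyset$. Then every object of $D_{S'}(X)$ is $S$-torsion.

*Proof.* Let $x\in X$. Since $S$ does not fix $x$, there is an $S'$-eigenfunction $f\in k[G]$ with $f(x)\ne0$ whose weight $\chi$ is nontrivial on $S$. On the open set $\{f\ne0\}$, the function $f$ trivializes the equivariant line bundle defined by $\chi$. So $c_1(\chi)$ acts by zero there. Conclude by Noetherian induction and the open–closed triangle. ∎

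For the rest of this section, assume the hypotheses of Theorem C.

**Proposition 4.2.** The groups $\operatorname{Ext}^i_G(A,B)$ and $\operatorname{Ext}^i_G(B,A)$ vanish for $i\gg0$.

*Proof.* Let $R=H^*(BT,\Lambda)=\operatorname{Sym}(X^*(T)\otimes\Lambda)$. Let $J\subset R$ be the homogeneous ideal annihilating $\mathrm{id}_A$ in $\operatorname{Ext}_T^*(A,A)$. We claim that $R/J$ is finite-dimensional. By the Nullstellensatz, it suffices to find, for each nonzero additive homomorphism $\xi:X^*(T)\to\bar\Lambda$, an element of $J$ that does not vanish at $\xi$.

Let $S\subset T$ be the subgroup with character group $X^*(T)/\ker\xi$. It is a nontrivial torus if $\Lambda=\mathbb K$, and a nontrivial elementary abelian $\ell$-group if $\Lambda=\mathbb F$. We have $\chi|_S\ne1$ if and only if $\xi(\chi)\ne0$. So it is enough to show that $A\in D_T(G)$ is $S$-torsion.

*The group $L=Z_G(S)$ is a proper Levi subgroup.* This is clear if $S$ is a torus. Otherwise let $\sigma\in S$. Its centralizer is connected, by Steinberg's theorem for groups with simply connected derived group. Since $\ell$ is good, the quotient of the root lattice by the span of a closed subsystem has no $\ell$-torsion [SS, I.4]. So any root in the rational span of $\{\alpha:\alpha(\sigma)=1\}$ is itself trivial on $\sigma$. Thus $Z_G(\sigma)$ is a Levi subgroup. Its derived group is again simply connected and $\ell$ is again good for it, so we can iterate over generators of $S$. Finally $L\ne G$, because $\ell\nmid|Z(G)|$.

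Choose a parabolic $P$ with Levi factor $L$, and let $\pi':P\smallsetminus L\to L$ be the restriction of $\pi$. There is a triangle in $D_T(L)$
$$\pi'_!(A|_{P\smallsetminus L})\longrightarrow\operatorname{Res}_PA\longrightarrow A|_L .$$
The first term is $S$-torsion by Lemma 4.1, and the second is zero. So $A|_L$ is $S$-torsion. Lemma 4.1 also applies to $A|_{G\smallsetminus L}$. Hence $A$ is $S$-torsion, which proves the claim.

The $R$-module $\operatorname{Ext}_T^*(A,B)$ is finitely generated, by the spectral sequence starting from $R\otimes\operatorname{Ext}^*(A,B)$. It is killed by $J$, so it is finite-dimensional.

The map $R\to H^*(G/T,\Lambda)$ is surjective, because $\operatorname{char}\Lambda$ is not a torsion prime for $G$ [De]. (The torsion primes of a simply connected group are bad.) By Leray–Hirsch, $\operatorname{Ext}_G^*(A,B)$ is a direct summand of $\operatorname{Ext}_T^*(A,B)$. The same argument applies to $\operatorname{Ext}^*_G(B,A)$. ∎

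*Proof of Theorem C.* The $G$-torsor $G\to[G/G]$ gives a spectral sequence
$$E_2^{i,j}=\operatorname{Ext}_G^i(A,B)\otimes H^j(G,\Lambda)\ \Longrightarrow\ \operatorname{Ext}^{i+j}(A,B).$$
There is no monodromy, because $G$ is connected.

Suppose $\operatorname{Ext}_G^*(A,B)\ne0$. By Proposition 4.2 it has a top degree $m$. The corner term $E_2^{m,h}$ is nonzero, and no nonzero differential enters or leaves it. So $\operatorname{Ext}^{m+h}(A,B)\ne0$, and Corollary 3.4 forces $m\le0$. Negative Ext groups vanish by perversity. The same argument applies to $\operatorname{Ext}_G^*(B,A)$.

Now let $A$ be simple. It is supported on $Y$, so $A=IC(\bar C,\mathcal E)[\dim C]$ for a conjugacy class $C$. Let $\iota:\bar C\smallsetminus C\hookrightarrow G$ be the inclusion, and let $B$ be a simple equivariant perverse sheaf on $\bar C\smallsetminus C$. Then $\operatorname{Ext}_G^*(A,\iota_*B)$ and $\operatorname{Ext}_G^*(\iota_*B,A)$ vanish in all degrees, including degree $0$. Such $B$ generate $D_G(\bar C\smallsetminus C)$. Hence $\iota^*A=\iota^!A=0$, and $\mathcal E$ is clean. ∎

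## 5. Integral cleanness

We say that an equivariant $\mathbb K$-local system on a unipotent class is *cuspidal* if its IC extension is a cuspidal complex. We do not require it to be irreducible. For irreducible local systems this agrees with Lusztig's definition [L2], by Lemma 2.1.

**Proposition 5.1.** Let $G$ be semisimple and simply connected. Let $\mathcal E_{\mathbb O}$ be a free equivariant local system on a unipotent class $C$, with $\mathcal E_{\mathbb K}$ cuspidal. Then $\mathcal E_{\mathbb K}$ is clean. If $\ell$ is very good, then $\mathcal E_{\mathbb O}$ is clean.

*Proof.* The local system $\mathcal E_{\mathbb K}$ is semisimple, so the first assertion follows from Theorem C.

Let $A_{\mathbb O}$ be the intermediate extension of $\mathcal E_{\mathbb O}[\dim C]$ for the usual perverse t-structure. It is torsion-free, since a torsion subobject would be supported on the boundary. So $A_{\mathbb F}=A_{\mathbb O}\otimes^L\mathbb F$ is perverse. Put $A_{\mathbb K}=A_{\mathbb O}\otimes\mathbb K$.

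Let $P$ be a proper parabolic and $x\in P$. The perfect $\mathbb O$-complex $R\Gamma_c(xU_P,A_{\mathbb O})$ has torsion cohomology. So every stalk of $\operatorname{Res}_PA_{\mathbb F}$ has Euler characteristic zero. This complex is perverse by Lemma 2.1. A nonzero perverse sheaf has nonzero stalk Euler characteristic at a general point of its support. Hence $\operatorname{Res}_PA_{\mathbb F}=0$.

By exactness, every composition factor of $A_{\mathbb F}$ is cuspidal. By Theorem C, each is the extension by zero of a clean local system on some class $C'$, placed in degree $-\dim C'$.

Let $x\in C'\ne C$. The Euler characteristic of $(A_{\mathbb F})_x$ is $(-1)^{\dim C'}$ times the total rank of the composition factors attached to $C'$. It also equals the Euler characteristic of $(A_{\mathbb K})_x$, which is zero by the first assertion. So all composition factors are attached to $C$. Thus $\mathcal E_{\mathbb F}$ is an iterated extension of clean local systems. It is therefore clean, and so is $\mathcal E_{\mathbb O}$. ∎

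### Reduction to unipotent classes

Return to the setting of Theorem A. Write $A$ for the character sheaf and put $Z=Z(G)^\circ$. We use two basic facts from [L3, 3.12, 6.9, 7.1], neither of which depends on cleanness.

- $A$ is cuspidal in our sense ("strongly cuspidal" in [L3]).
- $\Sigma$ is a single orbit of $G\times Z$, and $\mathcal E_{\mathbb K}$ is equivariant. Here $(g,z)$ acts by $x\mapsto z^mgxg^{-1}$, for some $m\geq 1$ invertible in $k$.

The lattice $\mathcal E_{\mathbb O}$ is also equivariant, since $G\times Z$ is connected.

Let $\mathcal U_H$ be the unipotent variety of $H$, and put $\mathcal C=\{v\in\mathcal U_H:sv\in\Sigma\}$. This is a nonempty finite union of $H$-classes of equal dimension, so each class is open and closed in $\mathcal C$. Let $\mathcal E'$ be the pullback of $\mathcal E$ to $\mathcal C$ under $v\mapsto sv$.

**Lemma 5.2.** For each of the three coefficient rings, $\mathcal E$ is clean if and only if $\mathcal E'$ is clean. Moreover, $\mathcal E'_{\mathbb K}$ is cuspidal for $H$ on each class of $\mathcal C$.

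*Proof.* Let $G_{[s]}$ be the closed set of elements whose semisimple part is conjugate into $Zs$. It contains $\bar\Sigma$. Consider the surjection
$$\nu:G\times Z\times\mathcal U_H\to G_{[s]},\qquad(g,z,v)\mapsto z^mgsvg^{-1}.$$
Let $H'$ be the open set of $x\in H$ for which $\operatorname{Ad}(x)-1$ is invertible on $\mathfrak g/\mathfrak h$. The conjugation map $G\times H'\to G$ is smooth. The set $Zs\,\mathcal U_H$ is open and closed in $H'\cap G_{[s]}$, and multiplication $Z\times s\,\mathcal U_H\to Zs\,\mathcal U_H$ is finite and bijective. So $\nu$ is a composite of smooth maps and a universal homeomorphism.

By equivariance, $\nu^*\mathcal E$ is the pullback of $\mathcal E'$ to $\nu^{-1}(\Sigma)=G\times Z\times\mathcal C$. Smooth base change proves the first assertion. It also shows that $A|_{s\mathcal U_H}$ is a shift of the IC extension of $\mathcal E'_{\mathbb K}$.

Let $Q$ be a proper parabolic of $H$, defined by a cocharacter of $H$. Let $P$ be the proper parabolic of $G$ defined by the same cocharacter. For $v\in Q$ unipotent, conjugation gives a morphism
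$$U_P\times^{U_Q}svU_Q\longrightarrow svU_P .$$
It is bijective, because the semisimple part of each element of $svU_P$ is $U_P$-conjugate to $s$, and $Z_{U_P}(s)=U_Q$. A bijective morphism of smooth irreducible varieties is a universal homeomorphism. So $R\Gamma_c(svU_Q,A)$ is a shift of $R\Gamma_c(svU_P,A)=0$. The other cosets of $U_Q$ in $Q$ contain no unipotent elements. This proves cuspidality. ∎

*Proof of Theorem A(1),(2).* Let $\tilde H$ be the simply connected cover of the derived group of $H$. The map $\mathcal U_{\tilde H}\to\mathcal U_H$ is a universal homeomorphism, and it matches the cosets occurring in the definition of cuspidality. Apply Lemma 5.2, and then Proposition 5.1 to $\tilde H$. ∎

*Proof of Corollary B.* Let $k=\mathbb C$, let $\ell$ be rather good, and let $\mathcal E_{\mathbb K}$ be an irreducible cuspidal local system on a nilpotent orbit. Regard it as equivariant for the simply connected cover $\tilde G$ of the derived group.

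For each factor $SL_m$ of $\tilde G$, the centre $\mu_m$ acts faithfully on $\mathcal E_{\mathbb K}$ [L2, 10.3]. This action factors through $Z(G)/Z(G)^\circ$, so $\ell\nmid m$. Thus $\ell$ is very good.

The exponential identifies the nilpotent cone equivariantly with the unipotent variety of $\tilde G$. For nilpotent $x\in\operatorname{Lie}P$, it sends $x+\operatorname{Lie}U_P$ onto $\exp(x)U_P$, so it preserves cuspidality. By Proposition 5.1 and the comparison between the étale and classical topologies, $\mathcal E_{\mathbb F}$ is clean. In particular its IC extension vanishes on the boundary of the orbit, which is the assertion of the conjecture. ∎

## 6. The converse

Recall that a unipotent element $u$ of a semisimple group $G$ is *distinguished* if $Z_G(u)^\circ$ is unipotent. A unipotent class carrying a nonzero cuspidal local system is distinguished [L2, Proposition 2.8].

**Lemma 6.1.** A clean equivariant $\mathbb K$-local system $\mathcal L$ on a distinguished unipotent class $C$ of a semisimple group is cuspidal.

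*Proof.* By cleanness, $A=j_!\mathcal L[\dim C]$ is perverse. Let $P=LU_P$ be a proper parabolic and take $S=S'=Z(L)^\circ$. Since $C^S=\emptyset$, Lemma 4.1 shows that $A$ is $S$-torsion. Hence so is $\operatorname{Res}_PA$, and so are its stalks.

The complex $\operatorname{Res}_PA$ is perverse. If it were nonzero, it would have a nonzero stalk concentrated in one degree. In $D_S(\mathrm{pt})$ such a stalk is a shifted constant sheaf. It is not $S$-torsion, because $H^*(BS,\mathbb K)$ is a domain in which $c_1(\chi)\ne0$ for $\chi\ne1$. ∎

We now use the following facts from Lusztig's classification [L2, §§10–15]. Let $G$ be almost simple and simply connected, with $p$ zero or good if $G$ is exceptional. Consider an irreducible cuspidal local system on the class of a unipotent element $u$, and put $\Gamma=Z_G(u)/Z_G(u)^\circ$.

- In types $B$, $C$, $D$, the group $\Gamma$ is a $2$-group.
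- In type $A_{m-1}$, the local system has rank one and order $m$.
- In type $E_6$, it has rank one and order $6$.
- In types $G_2$, $F_4$, $E_7$, $E_8$, it has rank one and order $2$. The group $\Gamma$ is respectively $\mathfrak S_3$, $\mathfrak S_4$, $\mathfrak S_3\times\mathbb Z/2$, $\mathfrak S_5$.

*Proof of Theorem A(3).* Suppose that $\mathcal E_{\mathbb O}$ is clean.

**Step 1: reduction to an almost simple group.** By Lemma 5.2 we may work on a unipotent class of $\tilde H$.

Consider an equivariant local system on a class $C_1\times C_2$ in a product $G_1\times G_2$. Its pullback along an orbit map $G_2\to C_2$ is the external product of its restriction to $C_1\times\{u_2\}$ with a constant sheaf. The orbit map is smooth up to a universal homeomorphism. So cleanness passes to this restriction. So does cuspidality, by considering the parabolics $P_1\times G_2$.

We may therefore assume that $G$ is almost simple and simply connected, that the classification above applies, and that $\ell$ is not very good. The local system $\mathcal E_{\mathbb O}$ is nonzero and clean on a distinguished unipotent class $j:C\hookrightarrow G$, and $\mathcal E_{\mathbb K}$ is a sum of irreducible cuspidal local systems.

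**Step 2: reduction to rank one.** The local system $\mathcal E_{\mathbb F}$ has a nonzero direct summand $\mathcal N$ that is an iterated self-extension of $\mathcal L_{\mathbb F}$, for some equivariant rank-one $\mathcal L_{\mathbb O}$ of order prime to $\ell$. Indeed, in types $B,C,D$ we have $\ell=2$, and $\mathcal L$ is constant. In the other types $\Gamma$ acts through an abelian quotient, and $\mathcal L$ is the prime-to-$\ell$ part of one of the cuspidal characters.

We claim that $\mathcal L_{\mathbb F}$ is clean. Otherwise, choose a boundary point $y$ with $(j_*\mathcal L_{\mathbb F})_y\ne0$, and let $i$ be the lowest degree of this stalk. Choose an exact sequence $0\to\mathcal L_{\mathbb F}\to\mathcal N\to\mathcal N'\to0$. Then $H^{i-1}(j_*\mathcal N')_y=0$. So $H^i(j_*\mathcal L_{\mathbb F})_y$ embeds in $H^i(j_*\mathcal N)_y=0$, a contradiction.

The constant sheaf on $C$ is not clean, since $\mathcal H^0(j_*\mathbb F)$ is nonzero at $1\in\bar C\smallsetminus C$. This excludes types $B,C,D$.

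In the other types, $\mathcal L_{\mathbb K}$ is clean, hence cuspidal by Lemma 6.1, and its order is prime to $\ell$. This excludes types $A$ and $E_6$, and it excludes $\ell=2$.

In the remaining cases, $G$ has type $G_2$, $F_4$, $E_7$ or $E_8$, the prime $\ell$ is odd and bad, and $\mathcal L$ has order $2$. In each of these cases $\ell$ divides $|\Gamma|$.

**Step 3: Smith theory.** Fix $u\in C$. Lift an element of order $\ell$ in $\Gamma$ to $Z_G(u)$ and take its semisimple part $\sigma$. Since $Z_G(u)^\circ$ is unipotent, $\sigma$ has order $\ell$.

The group $M=Z_G(\sigma)$ is connected and contains $u$. It is semisimple, since $Z(M)^\circ\subset Z_G(u)^\circ$, and $u$ is distinguished in it. As $|Z(G)|\le2$, the image of $\sigma$ in $G_{ad}$ is isolated of order $\ell$. By the Borel–de Siebenthal list, $M$ has one of the types
$$A_2,\quad A_2A_2,\quad A_2A_5,\quad A_8,\quad A_2E_6,\quad A_4A_4.$$
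In particular, $M$ has a factor of type $A_{m-1}$ with $m\ge3$.

Let $C_M$ be the $M$-class of $u$. Orbit maps for $G$ are separable, because $p$ is zero or very good here. So for $v\in C\cap M$, the space $(T_vC)^\sigma$ is the image of $\mathfrak g^\sigma=\operatorname{Lie}M$. Every $M$-class in $C\cap M$ is therefore open, and $C_M$ is open and closed in $C\cap M$.

Take $S=S'=\langle\sigma\rangle$ and $\Lambda=\mathbb F$. Let $\iota:C\cap M\hookrightarrow C$ be the inclusion of the fixed points. By Lemma 4.1, the cone of $\mathcal L_{\mathbb F}\to\iota_*\iota^*\mathcal L_{\mathbb F}$ is $S$-torsion. Let $y\in\bar C_M\smallsetminus C_M$. Then $y\notin C$, so $(j_*\mathcal L_{\mathbb F})_y=0$. Hence
$$W=(j_*\iota_*\iota^*\mathcal L_{\mathbb F})_y\in D_S(\mathrm{pt})$$
is $S$-torsion.

The group $S$ acts trivially on $M$. It also acts trivially on the stalks of $\iota^*\mathcal L_{\mathbb F}$, which are one-dimensional in characteristic $\ell$. So $W$ is pulled back along $BS\to\mathrm{pt}$, and
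$$\operatorname{Ext}_S^*(W,W)=H^*(BS,\mathbb F)\otimes\operatorname{Ext}^*(W,W).$$
Each $c_1(\chi)$ with $\chi\ne1$ is a non-zero-divisor in $H^*(BS,\mathbb F)$. Therefore $W=0$.

Since $C_M$ is open and closed in $C\cap M$, it follows that $\mathcal L_{\mathbb F}|_{C_M}$ is clean in $M$. Then $\mathcal L_{\mathbb K}|_{C_M}$ is clean, hence cuspidal by Lemma 6.1. Restricting to the factor of type $A_{m-1}$ as in Step 1 gives a rank-one cuspidal local system for $SL_m$ of order at most $2$. By the classification its order is $m\ge3$. This contradiction completes the proof. ∎
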